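# Curves of growing genus near the Hasse–Weil bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every prime power $q$ and every genus $g\ge1$, some curve of genus $g$ over $\mathbb F_q$ has $q+1+2g\sqrt q\,\big(1-O(q^{-1/(16g)})\big)$ rational points, with an absolute implied constant. The Hasse–Weil bound is thus asymptotically attained whenever $g=o(\log q)$, which is the whole range predicted by the random matrix model. The same holds for Weil's bound on quadratic character sums, and more generally the zeros of the zeta function can be prescribed approximately. We also give a lower bound valid for all $g\le q$. The proofs compare a weighted first moment with its Haar average, by means of uniform homological stability.

**Contents.** 1. Introduction. 2. Statement of the results. 3. Probabilistic model. 4. Small genus. 5. Large genus. 6. Traces of random symplectic matrices. 7. Examples: stable families.

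## 1. Introduction

Let $\mathbb F_q$ be a finite field. By a *curve* we mean a smooth, projective, geometrically connected one. We write $N_q(g)$ for the largest number of rational points on a curve of genus $g$ over $\mathbb F_q$. The Hasse–Weil bound states that
$$N_q(g)\le q+1+2g\sqrt q .$$

### 1.1. Sharpness for growing genus

We are interested in how fast $g$ may grow with $q$ if the relation
$$N_q(g)-q-1\sim 2g\sqrt q\qquad(q\to\infty)\tag{1.1}$$
is to hold over all finite fields, and in particular over prime fields.

**Example 1.1.** Let $q$ be odd, let $\eta$ be the quadratic character of $\mathbb F_q$, and let $f$ be squarefree of degree $d=2g+1$. The curve $y^2=f(x)$ has $q+1+\sum_x\eta(f(x))$ points. For these curves, we are asking in which degrees Weil's bound
$$\Big|\sum_{x\in\mathbb F_q}\eta(f(x))\Big|\le(d-1)\sqrt q$$
is asymptotically attained.

A standard heuristic suggests the answer. The group $\mathrm{USp}(2g)$ has dimension $2g^2+g$, so the matrices whose eigenvalues lie within $\varepsilon$ of $-1$ have Haar measure roughly $\varepsilon^{2g^2}$. There are roughly $q^{3g}$ curves of genus $g$. If their Frobenius classes behave like random matrices, then $N_q(g)-q-1$ should fall short of $2g\sqrt q$ by a proportion of about $q^{-3/g}$. In the absence of special constructions, (1.1) should therefore hold exactly when
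$$g=o(\log q).\tag{1.2}$$

### 1.2. Earlier results

The following cases have been studied.

- For $g\le2$, the value of $N_q(g)$ is known from the work of Deuring, Waterhouse and Serre, and it lies within a bounded distance of the Hasse–Weil bound. Serre [Ser20] asked whether this persists for each fixed $g$. See [Lau02] for $g=3$.
- Bergström, Howe, Lorenzo García and Ritzenthaler [BHLR24] deduced (1.1) for *fixed* $g$ from the equidistribution theorem of Katz and Sarnak [KS99]. Uniformly in $g\ge2$, they proved $N_q(g)\ge q+4\sqrt q-O(1)$. This is the closest earlier work.
- When $q$ is a square, there are curves of certain large genera that attain the bound. These constructions do not apply to prime fields.
- Elkies, Howe, Kresch, Poonen, Wetherell and Zieve [EHK+04] showed that $N_q(g)\gg g\log q$. This bound exceeds $q$ only when $g\gg q/\log q$.

Deligne's theorem, on which the Katz–Sarnak theory rests, saves a factor $q^{-1/2}$ in each Weyl sum. This is enough to detect a set of measure $\varepsilon^{2g^2}$ only for $g$ up to about $\sqrt{\log q}$.

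### 1.3. Reaching the logarithmic threshold

We prove (1.1) in the full range (1.2).

**Theorem.** *There is an absolute constant $c_0$ such that, for every prime power $q$ and every $g\ge1$,*
$$N_q(g)\ge q+1+2g\sqrt q\,\big(1-c_0\,q^{-1/(16g)}\big).$$
*Moreover, if $q$ and $d\ge3$ are odd, there is a monic squarefree $f\in\mathbb F_q[x]$ of degree $d$ with*
$$\sum_{x\in\mathbb F_q}\eta(f(x))\ge(d-1)\sqrt q\,\big(1-c_0\,q^{-1/(34d)}\big).$$

The exponent has the predicted order $1/g$. We do not prove the converse part of the heuristic, that (1.1) fails over prime fields beyond the range (1.2). Nor does the theorem decide Serre's question on bounded distance.

The deep input is the uniform twisted homological stability theorem of Miller, Patzt, Petersen and Randal-Williams [MPPRW]. It replaces the saving $q^{-1/2}$ by $q^{-cg}$ for all but a few Weyl sums. Such savings were used for moments of $L$-functions in [BDPW] and [MPPRW], and for ratios in [Wan24]. We use them to detect events of probability as small as $q^{-cg}$.

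The general statements are given in the next section.

## 2. Statement of the results

### 2.1. Frobenius classes

Let $G=\mathrm{USp}(2g)$. Integrals over $G$ are taken with respect to the Haar probability measure. The eigenvalues of $x\in G$ are $e^{\pm i\theta_j(x)}$ with $0\le\theta_1(x)\le\dots\le\theta_g(x)\le\pi$. We measure the distance between conjugacy classes by
$$\rho(x,y)^2=\frac1g\sum_{j=1}^g\big(\theta_j(x)-\theta_j(y)\big)^2 .$$

A curve $C$ of genus $g$ over $\mathbb F_q$ determines a conjugacy class $\Theta_C$ in $G$ such that the numerator of its zeta function is $\det(1-\sqrt q\,T\Theta_C)$. In particular,
$$|C(\mathbb F_q)|=q+1-\sqrt q\,\operatorname{tr}\Theta_C .$$

The irreducible representations $V_\lambda$ of $G$ are indexed by the partitions $\lambda$ with at most $g$ parts. We write $\chi_\lambda$ for the character of $V_\lambda$, which is real, and $d_\lambda$ for its dimension. If $V$ is the standard representation, then $V_\lambda$ is a summand of the Schur functor $\mathbb S_\lambda(V)\subset V^{\otimes|\lambda|}$ (see [FH91, §17.3]).

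### 2.2. Stable families

Let $\mathcal Q$ be a set of prime powers. A *family* is given, for each $g\ge1$ and $q\in\mathcal Q$, by a nonzero finite positive measure $\mu_{g,q}$ on the set of isomorphism classes of curves of genus $g$ over $\mathbb F_q$. A curve *belongs to the family* if it has positive mass. For a class function $\phi$ on $G$, we put
$$W(\phi)=\sum_C\mu_{g,q}(C)\,\phi(\Theta_C).$$

**Definition 2.1.** Let $s\ge2$ and $a\ge1$ be integers. A family is *$(s,a)$-stable* if for every $g$ there are numbers $b_k(\lambda)\ge0$ with the following properties.

1. (Weyl sums) For all $q\in\mathcal Q$ and all $\lambda$,
$$\big|W(\chi_\lambda)-\delta_{\lambda=\varnothing}\big|\le\sum_{k\ge1}b_k(\lambda)\,q^{-k/2}.$$
2. (Total size) We have $\sum_{k\ge1} b_k(\lambda)\le(2g)^{ag}d_\lambda$.
3. (Low degrees) If $1\le k<\lfloor g/s\rfloor$, then $b_k(\lambda)=0$ for $|\lambda|>ak$, and $b_k(\lambda)\le(2g)^{ak}$ for all $\lambda$.

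### 2.3. Small genus

**Theorem 2.2.** *Consider an $(s,a)$-stable family. For every $g\ge1$, every $q\in\mathcal Q$ and every $y\in G$, the family contains a curve $C$ of genus $g$ over $\mathbb F_q$ such that*
$$\rho(\Theta_C,y)^2\ll_a q^{-1/(4sg)} .$$

**Remark 2.3.** Suppose that $g\to\infty$ with $g=o(\log q)$. The theorem then shows that every probability measure on $[0,\pi]$ is the limiting distribution of the Frobenius angles of suitable curves of genus $g$ over $\mathbb F_q$.

### 2.4. Large genus

**Theorem 2.4.** *Let $q$ be a prime power, let $1\le g\le q$, and put $u=g/\log q$. Then*
$$N_q(g)-q\gg\frac{g\sqrt q}{\sqrt{(1+u)\log(2+u)}},$$
*with an absolute implied constant.*

Thus $N_q(g)-q$ has exact order $g\sqrt q$ as long as $g/\log q$ is bounded. For $g\ge\log q$, the Gaussian tail of the trace of a random matrix suggests an excess of order $\sqrt{gq\log q}$. Theorem 2.4 reaches this up to a factor $\sqrt{\log(2+u)}$.

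### 2.5. Examples

The next proposition is proved in Section 7.

**Proposition 2.5.**

1. *There is a $(4,195)$-stable family for which $\mathcal Q$ is the set of all prime powers.*
2. *For odd $q$, the curves $y^2=f(x)$, with $f$ monic and squarefree of degree $2g+1$, form a $(17,5)$-stable family.*

Since $-\cos\theta\ge1-(\pi-\theta)^2/2$, every curve satisfies
$$|C(\mathbb F_q)|\ge q+1+2g\sqrt q\,\Big(1-\tfrac12\rho(\Theta_C,-1)^2\Big).$$
The theorem of the introduction therefore follows from Theorem 2.2 with $y=-1$, applied to these two families.

### 2.6. Weighted moments of random symplectic matrices

We call a real linear combination $\phi=\sum_\lambda\widehat\phi(\lambda)\chi_\lambda$ of finitely many characters a *test function*. We put
$$\|\phi\|_*=\sum_\lambda|\widehat\phi(\lambda)|\,d_\lambda,\qquad\|\phi\|_1=\int_G|\phi| .$$
Both theorems need a probability density on $G$ under which the trace is large, but whose norm $\|\cdot\|_*$ is moderate.

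**Proposition 2.6.** *Let $1\le h\le g$ and $L\ge1$ be integers, and put $N=h+L+1$. There is a test function $R=R_{h,L}$ such that*
$$\int_GR^2=1,\qquad\int_G\operatorname{tr}\cdot R^2=2\sum_{j=1}^h\cos\frac{j\pi}N .$$
*Moreover:*

1. *if $h=g$, then $\|R^2\|_*\le(eN/g)^{2g^2+g}$;*
2. *if $h=L$, then $\|R^2\|_*\le(14g^2/L^2)^{L^2}$.*

The proof is given in Section 6.

## 3. Probabilistic model

We model $\Theta_C$ by a Haar-distributed element of $G$. Fix an $(s,a)$-stable family and put
$$\kappa=\max(1,\lfloor g/s\rfloor).$$
Since $g<s(\kappa+1)$, we have
$$\kappa\le g\qquad\text{and}\qquad g+1\le2s\kappa.\tag{3.1}$$

### 3.1. Test functions

For a test function $\phi$ and $y\in G$, define
$$\phi_y(x)=\int_G\phi(x\,z\,y^{-1}z^{-1})\,dz .$$

**Lemma 3.1.** *Let $\phi,\psi$ be test functions.*

1. *We have $\|\phi\psi\|_*\le\|\phi\|_*\|\psi\|_*$ and $|\widehat\phi(\lambda)|\le d_\lambda\|\phi\|_1$.*
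2. *The function $\phi_y$ is a test function, with $\int\phi_y=\int\phi$, $\|\phi_y\|_1\le\|\phi\|_1$ and $\|\phi_y\|_*\le\|\phi\|_*$.*

*Proof.* We have $\chi_\lambda\chi_\mu=\sum_\nu m_\nu\chi_\nu$ with $m_\nu\ge0$ and $\sum_\nu m_\nu d_\nu=d_\lambda d_\mu$. This gives the first inequality. The second follows from $\widehat\phi(\lambda)=\int\phi\chi_\lambda$ and $|\chi_\lambda|\le d_\lambda$.

By Schur's lemma,
$$\int_G\chi_\lambda(xzy^{-1}z^{-1})\,dz=\frac{\chi_\lambda(x)\chi_\lambda(y^{-1})}{d_\lambda}.$$
Hence $\widehat{\phi_y}(\lambda)=\widehat\phi(\lambda)\chi_\lambda(y^{-1})/d_\lambda$. This proves all of (2) except the bound on $\|\phi_y\|_1$, which follows from the triangle inequality and the invariance of Haar measure. ∎

### 3.2. Accuracy of the model

As in [BDPW], we treat low and high degrees separately. For our purposes it is essential that the low degrees cost only $\|\phi\|_1$, since $\|\phi\|_*$ will be far larger than any fixed power of $q$ when $g$ is large.

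**Proposition 3.2.** *Let $q\in\mathcal Q$, and suppose that $r=(2g)^{2a}q^{-1/2}\le1/2$. For every test function $\phi$ and every $y\in G$,*
$$\Big|W(\phi_y)-\int_G\phi\Big|\le4r\,\|\phi\|_1+(2g)^{ag}q^{-\kappa/2}\,\|\phi\|_* .$$

*Proof.* By Lemma 3.1(2), it suffices to prove the bound with $\phi$ in place of $\phi_y$. Condition (1) of Definition 2.1 gives
$$\Big|W(\phi)-\int_G\phi\Big|\le\sum_{k\ge1}q^{-k/2}\sum_\lambda|\widehat\phi(\lambda)|\,b_k(\lambda).$$
By condition (2), the terms with $k\ge\kappa$ contribute at most $(2g)^{ag}q^{-\kappa/2}\|\phi\|_*$.

If $1\le k<\kappa$, then $\kappa=\lfloor g/s\rfloor$ and condition (3) applies. The $V_\lambda$ with $|\lambda|=n$ are pairwise non-isomorphic summands of $V^{\otimes n}$, so
$$\sum_{|\lambda|\le ak}d_\lambda\le\sum_{n=0}^{ak}(2g)^n\le2(2g)^{ak}.$$
By Lemma 3.1(1), the term of index $k$ is then at most
$$q^{-k/2}\cdot(2g)^{ak}\cdot2(2g)^{ak}\,\|\phi\|_1=2r^k\|\phi\|_1 .$$
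Summing over $k\ge1$ gives at most $4r\|\phi\|_1$. ∎

## 4. Small genus (Theorem 2.2)

### 4.1. Strategy and comparison with other approaches

The argument has three steps.

1. We construct a test function which has positive integral, but takes positive values only near the identity.
2. We move it to the class of $y$.
3. We deduce from Proposition 3.2 that its sum over the family is positive, so that it is positive at some $\Theta_C$.

The test function has the form $(\operatorname{tr}-\text{constant})\cdot R^2$. This device is familiar from the linear programming bounds of coding theory [MRRW77, Tie90] and from Soundararajan's resonance method [Sou08]. By comparison, the moment bounds of [BHLR24] use exact formulas for a few powers of the trace.

### 4.2. Choice of the parameters

Put
$$E=2g^2+g+2,\qquad Q=q^{\kappa/(2E)},\qquad B=2^{a+3}.$$
We have $4sg\kappa\ge E$. For $g\ge2$ this follows from (3.1), and for $g=1$ from $s\ge2$. Hence $Q^{-2}\le q^{-1/(4sg)}$, and it suffices to find a curve in the family with
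$$\rho(\Theta_C,y)^2\le200B^2Q^{-2}.\tag{4.1}$$

If $Q<3B$, any curve will do, because $\rho^2\le\pi^2$. Assume then that $Q\ge3B$, and let
$$N=\lfloor gQ/B\rfloor\ge3g,\qquad L=N-g-1\ge1,\qquad R=R_{g,L}.$$
Define
$$\Delta=\int_G(2g-\operatorname{tr})R^2=4\sum_{j=1}^g\sin^2\frac{j\pi}{2N}.$$
Since $2t/\pi\le\sin t\le t$ on $[0,\pi/2]$, and $g^3/3\le\sum_{j\le g}j^2\le g^3$, we have
$$g^3/N^2\le\Delta\le10g^3/N^2\le2g.\tag{4.2}$$

Our test function is
$$\phi=\big(2\Delta-(2g-\operatorname{tr})\big)R^2 .$$
As $2g-\operatorname{tr}\ge0$, we have $\int\phi=\Delta$ and $\|\phi\|_1\le3\Delta$.

The first factor of $\phi$ has norm $\|\cdot\|_*$ equal to $2g+|2\Delta-2g|\le4g$. By (4.2), $4g\le\Delta(eN/g)^2$. Lemma 3.1(1) and Proposition 2.6(1) therefore give
$$\|\phi\|_*\le\Delta\,(eN/g)^E\le\Delta\,(e/B)^E\,q^{\kappa/2}.$$

### 4.3. Conclusion

By (3.1), $q^{1/2}=Q^{E/\kappa}\ge B^{2g}$. Using $2g\le2^g$, we get
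$$r\le(2^a/B)^{2g}\le1/64,\qquad(2g)^{ag}\le2^{aE}.$$
Proposition 3.2 now yields
$$|W(\phi_y)-\Delta|\le\Delta\Big(\frac{12}{64}+\Big(\frac e8\Big)^E\Big)<\Delta .$$
So the family contains a curve $C$ with $\phi_y(\Theta_C)>0$.

Let $x\in G$ represent $\Theta_C$. By the definition of $\phi_y$, some conjugate $y'$ of $y$ satisfies $\phi(xy'^{-1})>0$, and hence $2g-\operatorname{tr}(xy'^{-1})<2\Delta$. In the Hilbert–Schmidt norm, this says that
$$\|x-y'\|^2=4g-2\operatorname{tr}(xy'^{-1})<4\Delta .$$

The Hoffman–Wielandt inequality [HW53] states that the eigenvalues of two normal matrices can be matched so that the sum of the squared distances is at most the squared Hilbert–Schmidt distance of the matrices. For $\alpha,\beta\in[-\pi,\pi]$ we have
$$\big||\alpha|-|\beta|\big|\le\tfrac\pi2\,|e^{i\alpha}-e^{i\beta}|.$$
Also, among all matchings of two lists of real numbers, the increasing one minimizes the sum of squared differences. Each angle occurs twice, so
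$$2g\,\rho(\Theta_C,y)^2\le\frac{\pi^2}4\cdot4\Delta .$$
By (4.2), $\rho(\Theta_C,y)^2\le50g^2/N^2$. Since $N\ge gQ/(2B)$, this proves (4.1), and with it Theorem 2.2. ∎

**Remark 4.1.** The exponent obtained is in fact $\kappa/(2g^2+g+2)$, which is asymptotic to $1/(2sg)$. Without condition (3) of Definition 2.1 we would have to take $\kappa=1$, and the range would shrink to $g=o(\sqrt{\log q})$.

## 5. Large genus (Theorem 2.4)

Write $\Lambda=(1+u)\log(2+u)$, where $u=g/\log q$.

### 5.1. Genus below a small power of $q$

**Proposition 5.1.** *Consider an $(s,a)$-stable family, and put $A=8s(a+6)$. If $q\in\mathcal Q$ and $q\ge(2g)^A$, the family contains a curve of genus $g$ over $\mathbb F_q$ with*
$$|C(\mathbb F_q)|-q-1\gg_s g\sqrt{q/\Lambda}.$$

*Proof.* Suppose that the integer $L$ satisfies $1\le L\le g$ and
$$L^2\log\frac{14g^2}{L^2}\le\frac{g\log q}{8s}.\tag{5.1}$$
Let $R=R_{L,L}$. From $\cos t\ge1-2t/\pi$ on $[0,\pi/2]$ we get
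$$\int_G\operatorname{tr}\cdot R^2\ge\frac{2L^2}{2L+1}\ge\frac{2L}3 .$$
Put $\phi=(\operatorname{tr}-L/3)R^2$. By Proposition 2.6(2) and (5.1),
$$\int\phi\ge\frac13,\qquad\|\phi\|_1\le3g,\qquad\|\phi\|_*\le3g\,q^{g/(8s)}.$$

Here $r\le(2g)^{-48}$, and $\kappa/2\ge g/(4s)$ by (3.1). The error in Proposition 3.2 is therefore at most
$$12g(2g)^{-48}+3g(2g)^{ag}q^{-g/(8s)}\le12g(2g)^{-48}+3g(2g)^{-6g}<\frac13 .$$
Taking $y=-1$, we find a curve with $\phi(-\Theta_C)>0$. It satisfies
$$|C(\mathbb F_q)|>q+1+L\sqrt q/3.$$

It remains to choose $L$. The value $L=1$ satisfies (5.1), because $14g^2\le(2g)^4$ and $q\ge(2g)^A$.

Let $X=cg/\sqrt\Lambda$ with $0<c\le1/2$, so that $X\le g$. Since $\Lambda\le(2+u)^2$,
$$X^2\log\frac{14g^2}{X^2}=\frac{c^2g^2}{\Lambda}\log\frac{14\Lambda}{c^2}\ll c^2\log(1/c)\,\frac{g^2}{1+u}\le c^2\log(1/c)\,g\log q .$$
Thus (5.1) holds with $X$ in place of $L$, provided that $c$ is small enough in terms of $s$. The left side of (5.1) increases with $L$ on $(0,g]$. We may therefore take $L=\max(1,\lfloor X\rfloor)$, which is at least $X/2$. ∎

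### 5.2. The remaining range

Here an elementary argument suffices. It combines a moment inequality in the style of [Tie90] with the use of double covers to adjust the genus, as in [EHK+04] and [BHLR24].

**Proposition 5.2.** *If $64\le g\le q$, then $N_q(g)-q-1\gg\sqrt{gq}$.*

*Proof.* Let $\epsilon$ be the quadratic character of $\mathbb F_q$ if $q$ is odd, and let $\epsilon(x)=(-1)^{\operatorname{Tr}_{\mathbb F_q/\mathbb F_2}(x)}$ if $q$ is even. For $1\le n\le q$, let $f$ be a uniformly random monic polynomial of degree $2n+1$, and put
$$S=S(f)=\sum_{x\in\mathbb F_q}\epsilon(f(x)),\qquad m_j=\mathbb E(S^j).$$

The values of $f$ at any $2n+1$ or fewer distinct points are independent and uniform. So for $j\le2n+1$, the moment $m_j$ is that of a sum of $q$ independent symmetric variables, each of variance at least $2/3$. In particular, the odd moments up to order $2n+1$ vanish. Keeping only the terms in which $n$ variables occur twice each, we get
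$$m_{2n}\ge(2n-1)!!\;n!\binom qn\Big(\frac23\Big)^n\ge\Big(\frac{2nq}{3e^2}\Big)^n\ge\Big(\frac{nq}{16}\Big)^n .$$

Let $t=(m_{2n}/m_{2n-2})^{1/2}$. Hölder's inequality gives $t\ge m_{2n}^{1/(2n)}$. The weight $w=S^{2n-2}(S+t)^2$ is nonnegative and satisfies
$$\mathbb E(w)=2m_{2n},\qquad \mathbb E(Sw)=2t\,m_{2n}.$$
Hence some $f$ has
$$S(f)\ge t\ge\sqrt{nq}/4 .$$

If $q$ is even, take $n=g$. The curve $y^2+y=f(x)$ has genus $g$ and $q+1+S(f)$ points, as required.

If $q$ is odd, take $n=\lfloor g/64\rfloor$, so that $n\le\sqrt{nq}/8$. Write $f=f_0f_1^2$, with $f_0$ monic and squarefree of degree $2g_0+1\le2n+1$. Since $\deg f_1\le n$, the curve $C_0:y^2=f_0(x)$ satisfies
$$|C_0(\mathbb F_q)|\ge q+1+S(f)-n\ge q+1+\sqrt{nq}/8 .$$

Choose an irreducible $P\in\mathbb F_q[x]$ of degree $g+1-2g_0$. This degree exceeds $\deg f_0$, so $P$ is coprime to $f_0$. Also, $P(x)$ has a pole of even order at the point at infinity of $C_0$. The double cover $z^2=P(x)$ of $C_0$ is thus ramified at exactly $2\deg P$ geometric points, and its genus is $2g_0-1+\deg P=g$.

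This cover and its quadratic twist have $2|C_0(\mathbb F_q)|$ rational points in total. One of them therefore has at least $|C_0(\mathbb F_q)|$. ∎

### 5.3. Proof of Theorem 2.4

We use the family of Proposition 2.5(1), so that $A$ is an absolute constant. There are three cases.

- If $q\ge(2g)^A$, Proposition 5.1 applies.
- If $q<(2g)^A$ and $g\ge64$, then $u\ge g/(A\log2g)$, and hence $\Lambda\gg g$. Proposition 5.2 gives the result.
- Only finitely many pairs $(g,q)$ remain. For these it is enough that $N_q(g)\ge q+1$, which follows by considering a separable double cover of $\mathbb P^1$ of genus $g$ and its quadratic twist. ∎

## 6. Traces of random symplectic matrices

We now prove Proposition 2.6. Let $\mathcal B$ be the set of partitions with at most $h$ parts, each at most $L$. The substitution $m_i=\lambda_i+h+1-i$ identifies $\mathcal B$ with the set of integer vectors satisfying
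$$N>m_1>\dots>m_h>0.\tag{6.1}$$

### 6.1. The weighted first moment

The Weyl character formula gives the Pieri rule
$$\operatorname{tr}\cdot\chi_\lambda=\sum_{\mu\sim\lambda}\chi_\mu ,$$
where $\mu$ runs over the partitions with at most $g$ parts that are obtained from $\lambda$ by adding or removing one box.

We look for an eigenvector of the graph that $\sim$ induces on $\mathcal B$. It is provided by the classical determinant for non-colliding walks (compare [KM59]). For $m\in\mathbb Z^h$, put
$$c(m)=\det\Big(\sin\frac{\pi jm_i}N\Big)_{1\le i,j\le h},\qquad\tau=2\sum_{j=1}^h\cos\frac{j\pi}N .$$
Let $\mathbf e_1,\dots,\mathbf e_h$ be the standard basis of $\mathbb Z^h$. Expanding the determinant and using $\sin(\alpha+\beta)+\sin(\alpha-\beta)=2\sin\alpha\cos\beta$, we get
$$\sum_{i=1}^h\big(c(m+\mathbf e_i)+c(m-\mathbf e_i)\big)=\tau\,c(m).$$

Suppose that $m$ satisfies (6.1) and that $m\pm\mathbf e_i$ does not. Then $m\pm\mathbf e_i$ has two equal coordinates, or a coordinate equal to $0$ or $N$. In either case $c(m\pm\mathbf e_i)=0$. Writing $c_\lambda=c(m)$, we obtain
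$$\sum_{\mu\in\mathcal B,\ \mu\sim\lambda}c_\mu=\tau c_\lambda\qquad(\lambda\in\mathcal B).$$

The $h$ vectors $(\sin(\pi jm/N))_{0<m<N}$, for $1\le j\le h$, are nonzero and mutually orthogonal. So not all the minors $c_\lambda$ vanish. Rescale them so that $\sum c_\lambda^2=1$, and set
$$R=\sum_{\lambda\in\mathcal B}c_\lambda\chi_\lambda .$$
By the orthonormality of characters, $\int R^2=1$ and
$$\int_G\operatorname{tr}\cdot R^2=\sum_{\lambda\in\mathcal B}c_\lambda\sum_{\mu\in\mathcal B,\ \mu\sim\lambda}c_\mu=\tau .$$

### 6.2. Bounding the dimensions

By Lemma 3.1(1) and the Cauchy–Schwarz inequality,
$$\|R^2\|_*\le\|R\|_*^2\le\sum_{\lambda\in\mathcal B}d_\lambda^2 .$$

Suppose that $h=g$. Weyl's dimension formula [FH91, §24.2] reads
$$d_\lambda=\frac{\prod_im_i\,\prod_{i<j}(m_i^2-m_j^2)}{\prod_{j=1}^g(2j-1)!}.$$
The numerator is at most $N^{g^2}$. Since $n!\ge g^ne^{-g}$ for all $n\ge0$, the denominator is at least $(g/e)^{g^2}$. Finally, $|\mathcal B|=\binom{N-1}g\le(eN/g)^g$. These three bounds prove (1).

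Suppose that $h=L$. Then $L\le g$, and $|\lambda|\le L^2$ for $\lambda\in\mathcal B$. The Cauchy decomposition
$$\operatorname{Sym}^n(V\otimes V)=\bigoplus_{|\lambda|=n}\mathbb S_\lambda(V)\otimes\mathbb S_\lambda(V)$$
gives
$$\sum_{\lambda\in\mathcal B}d_\lambda^2\le\sum_{n=0}^{L^2}\dim\operatorname{Sym}^n(V\otimes V)=\binom{4g^2+L^2}{L^2}\le\Big(\frac{5eg^2}{L^2}\Big)^{L^2}.$$
As $5e<14$, this proves (2). ∎

## 7. Examples: stable families

It remains to prove Proposition 2.5. Let $\mathcal X$ be one of the following.

- The moduli stack, over $\mathbb Z$, of curves of genus $g$ with a point and a nonzero tangent vector at that point. Its relative dimension is $n=3g-1$. Its complex points form a $K(\Gamma_g,1)$, where $\Gamma_g=\mathrm{Mod}_g^1$ is the mapping class group of a surface of genus $g$ with one boundary component.
- The space, over $\mathbb Z[1/2]$, of monic squarefree polynomials $f$ of degree $n=2g+1$, carrying the curves $y^2=f(x)$. Its complex points form a $K(\Gamma_g,1)$, where $\Gamma_g=\beta_{2g+1}$ is the braid group.

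Give each isomorphism class $x$ in $\mathcal X(\mathbb F_q)$ the mass $q^{-n}/|\mathrm{Aut}(x)|$, and let $\mu_{g,q}$ be the resulting measure on the underlying curves. The group $\Gamma_g$ acts on $V_\lambda$ through $\mathrm{Sp}_{2g}(\mathbb Z)$, and we put
$$b_k(\lambda)=\dim H_k(\Gamma_g;V_\lambda).$$

### 7.1. Weyl sums and group homology

**Lemma 7.1.** *Condition (1) of Definition 2.1 holds in both cases.*

*Proof.* This is a standard consequence of the trace formula; the hyperelliptic case is treated in [BDPW]. Choose a prime $\ell\nmid q$. The first cohomology of the universal curve gives rise to a lisse $\ell$-adic sheaf $\mathbb V_\lambda$ on $\mathcal X[1/\ell]$. It is pure of weight $|\lambda|$, and its Frobenius trace at a point with underlying curve $C$ is $q^{|\lambda|/2}\chi_\lambda(\Theta_C)$.

By the Grothendieck–Lefschetz formula ([Beh93] for stacks),
$$W(\chi_\lambda)=q^{-n-|\lambda|/2}\sum_{k\ge0}(-1)^k\operatorname{tr}\big(\mathrm{Frob}_q\mid H_c^{2n-k}(\mathcal X_{\overline{\mathbb F}_q},\mathbb V_\lambda)\big).$$
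By Deligne's theorem [Del80], the eigenvalues on the group of index $k$ have modulus at most $q^{(2n-k+|\lambda|)/2}$.

We claim that this group has dimension $b_k(\lambda)$. In the first case, $\mathcal X$ is the complement of a relative normal crossings divisor in a $\mathbb P^1$-bundle over $\overline{\mathcal M}_{g,1}$, which is smooth and proper over $\mathbb Z$. In the second case, the ordered configuration space has such a compactification, and one takes invariants under the symmetric group (compare [EVW16, §7]).

The base has generic characteristic zero, so $\mathbb V_\lambda$ is tame along the boundary, by Abhyankar's lemma. Its compactly supported cohomology therefore has the same dimensions over $\overline{\mathbb F}_q$ as over $\mathbb C$ [SGA4½, Th. finitude, Appendice]. Poincaré duality now gives the claim.

Finally, the image of $\Gamma_g$ is Zariski dense in $\mathrm{Sp}_{2g}$ (by [AC79] for the braid group). The term $k=0$ thus contributes $1$ if $\lambda=\varnothing$, and $0$ otherwise. ∎

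### 7.2. All curves

Let $\Gamma_g=\mathrm{Mod}_g^1$. We use three known results.

**(a) Cells** ([Har86]; see also [God07]). The group $\Gamma_g$ acts freely on a contractible cell complex whose cells correspond to the filling systems of disjoint arcs based at a point of the boundary. Such a system has at most $6g-2$ arcs.

**(b) Uniform stability** ([MPPRW, Theorem 1.1] and the paragraph following it). For every $\lambda$, the relative homology of the pair $(\Gamma_g,\Gamma_{g-1})$ with coefficients in the representations $V_\lambda$ vanishes in degrees less than $g/4$.

**(c) Stable cohomology** ([Kaw08]; see also [Loo96]). For $g$ large in terms of $k$ and $m$, the group $H^k(\Gamma_g;V^{\otimes m})$ is spanned by products of classes with constant coefficients and twisted Morita–Mumford classes. The latter are indexed by the partitions of $\{1,\dots,m\}$ into blocks $I$ carrying weights $i_I\ge0$, with $i_I\ge1$ if $|I|=1$. A block contributes a factor of degree $2i_I+|I|-2$. For a block of size $2$ and weight $0$, this factor is the symplectic form.

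Up to the action of $\Gamma_g$, a filling system of $j$ arcs is determined by the pairing of its $2j$ linearly ordered ends. By (a), $\Gamma_g$ therefore has a classifying space whose number of cells is at most
$$\sum_{j=1}^{6g}(2j-1)!!\le(12g)^{6g}\le(2g)^{24g}.$$
Hence
$$\sum_kb_k(\lambda)\le(2g)^{24g}d_\lambda,\tag{7.1}$$
which is condition (2).

Now let $1\le k<\lfloor g/4\rfloor$, and put $g'=4k+4\le g$. By (b) and the long exact sequence of the pair, $b_k(\lambda)$ has the same value in every genus $\ge g'$.

Take $m=|\lambda|$ in (c), and project $V^{\otimes m}$ onto $V_\lambda$. This kills every class involving the symplectic form, because $V_\lambda$ does not occur in $V^{\otimes(m-2)}$. Every other block $I$ has degree at least $|I|/3$. As $V_\lambda$ is self-dual, its homology and cohomology have the same dimension. It follows that $b_k(\lambda)=0$ for $|\lambda|>3k$.

If $|\lambda|\le3k$, we apply (7.1) in genus $g'\le8k$ and obtain
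$$b_k(\lambda)\le(2g')^{24g'+3k}\le(2g)^{195k}.$$
This is condition (3), and Proposition 2.5(1) follows.

### 7.3. Hyperelliptic curves

Let $\Gamma_g=\beta_{2g+1}$. The corresponding three results are the following.

**(a) Cells** ([Sal94]). The group $\beta_{2g+1}$ has a classifying space with $\binom{2g}k$ cells in dimension $k$.

**(b) Uniform stability** ([MPPRW, Proposition 1.5]). For every $\lambda$, the map $H_k(\beta_m;V_\lambda)\to H_k(\beta_{m+1};V_\lambda)$ is an isomorphism when $k\le(m-35)/34$.

**(c) Stable homology** ([BDPW, §7]). The stable group $H_k(\beta_\infty;V_\lambda)$ vanishes when $|\lambda|>4k$.

By (a), $b_k(\lambda)\le\binom{2g}kd_\lambda$. Thus $\sum_kb_k(\lambda)\le(2g)^{2g}d_\lambda$, which is condition (2).

If $1\le k<\lfloor g/17\rfloor$, then $k\le(2g+1-35)/34$, so $b_k(\lambda)$ equals its stable value by (b). By (c), it vanishes for $|\lambda|>4k$. For $|\lambda|\le4k$ we have
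$$b_k(\lambda)\le(2g)^kd_\lambda\le(2g)^{5k}.$$
This is condition (3), which completes the proof of Proposition 2.5. ∎
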